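\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\cY{\mathcal{Y}}
\def\ga{\mathfrak{a}}
\def\gb{\mathfrak{b}}
\def\gg{\mathfrak{g}}
\def\osp{\mathfrak{osp}}
\def\Wev{\mathcal{W}^{\mathrm{ev}}}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\pagestyle{plain}
\title{Trialities and truncations of orthosymplectic $Y$-algebras}
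\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The orthosymplectic $Y$-algebras of Gaiotto and Rap\v{c}\'ak depend on three integers and a level, and are conjectured to be symmetric in the three integers. Creutzig and Linshaw proved this at generic level when one of the integers is minimal. We prove it for all triples and at every irrational level. We also find a product formula for the Shapovalov determinants of the even spin $\cW_\infty$-algebra. It implies the conjecture of Proch\'azka and of Creutzig and Linshaw that the $Y$-algebras give all truncation curves of this algebra. Along each curve the ideals form a chain, and the quotients are exactly the $Y$-algebras.
\end{abstract}

\maketitle

\section{Introduction}

Gaiotto and Rap\v{c}\'ak \cite{GR} attached vertex algebras to junctions of three gauge theories, and conjectured that they are invariant under permutations of the three theories. For orthogonal and symplectic gauge groups, these $Y$-algebras are affine cosets of hook-type $\cW$-superalgebras. Creutzig and Linshaw \cite[Thm.~4.1]{CL2} proved this triality at generic level for eight families. They are the families in which the affine subalgebra is of type $\mathfrak{so}_n$, $\mathfrak{sp}_{2n}$ or $\osp_{1|2n}$, so that its finite-dimensional representations are completely reducible. In this paper we allow an arbitrary $\osp_{p|2q}$.

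A \emph{label} is a triple $a=(a_1,a_2,a_3)$ of positive integers, at most one of which is odd. Suppose first that $d=a_3-a_2\geq 0$. Let $U$ be an orthosymplectic superspace with
\begin{equation}\label{eq:U}
\dim U=(a_2-1\,|\,a_1-2)\quad (d\text{ odd}),\qquad \dim U=(a_2-2\,|\,a_1-1)\quad (d\text{ even}).
\end{equation}
Let $\gg=\osp(U\oplus\C^d)$, and let $f\in\gg$ be a nilpotent element with one Jordan block on $\C^d$ which acts by zero on $U$. We define $\cY^\psi(a)$ to be the $\mathrm{OSp}(U)$-invariant part of the affine coset of $\cW^k(\gg,f)$, where $\psi=k+h^\vee$. The normalizations and the case $d=0$ are given in Section \ref{sec:hook}. For $a_2>a_3$ we set $\cY^\psi(a_1,a_2,a_3)=\cY^{1-\psi}(a_1,a_3,a_2)$.

\begin{mainthm}[Theorem \ref{thm:main}]\label{mt1}
For every label $a$,
$$\cY^{\psi}(a_1,a_2,a_3)\cong\cY^{\psi'}(a_2,a_1,a_3)\cong\cY^{\psi''}(a_3,a_2,a_1),\qquad \psi'=\frac1\psi,\qquad \frac1\psi+\frac1{\psi''}=1.$$
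These isomorphisms hold for the one-parameter vertex algebras, and also for the cosets at every level $\psi\in\C\setminus\Q$.
\end{mainthm}

The theorem of \cite{CL2} is the case where $\min a_i\leq 2$ and $\psi$ is generic. For all other labels the algebras are not simple. They therefore cannot be identified by their truncation curves alone, as is done in \cite{CL2}.

\subsection{Truncation curves}
Let $\Wev(c,\lambda)$ be the even spin $\cW_\infty$-algebra of Kanade and Linshaw \cite{KL}, and let $\det_N\in\C[c,\lambda]$ be its Shapovalov determinant in weight $N$. We use the coordinates $(\psi,\eta)$ of Proch\'azka \cite{Pr}. Put
$$h=(h_1,h_2,h_3)=(1,-\psi,\psi-1),\qquad \sigma_2=\sum_{i<j}h_ih_j,\qquad \sigma_3=h_1h_2h_3,\qquad \tau=\frac{\sigma_2}{\eta^2},$$
\begin{equation}\label{eq:clambda}
c=\frac{(\eta+h_1)(\eta+h_2)(\eta+h_3)}{2\sigma_3},\qquad \lambda=\frac{c-46+(19c-34)\tau}{7(c-1)(5c+22)(1+7\tau)}.
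\end{equation}
A label $a$ determines the line $\ell_a$ with equation $\eta=a\cdot h$. Let $m_N(a)$ be the difference between the dimensions in weight $N$ of $\Wev(c,\lambda)$ and of $\cY^\psi(a)$. It is given explicitly by \eqref{eq:mN}, and it vanishes for $N<\frac12a_1a_2a_3$.

List with repetition all factors $\partial^iW^{2j}$ of all monomials in the PBW basis of $\Wev(c,\lambda)$ in weight $N$. Let $r_N$ be the length of this list, and let $e_N$ be the sum of $j-1$ over it.

\begin{mainthm}[Theorem \ref{thm:det}]\label{mt2}
For each $N\geq4$ there is a constant $C_N\neq0$ such that
$$\frac{\det_N}{\det_4^{\,e_N}}=C_N\,\frac{\Pi_N}{\Pi_4^{\,e_N}},\qquad\text{where}\quad \Pi_N=\sigma_3^{-r_N}\prod_{\text{labels }a}(\eta-a\cdot h)^{m_N(a)}.$$
\end{mainthm}

Dividing by $\det_4^{\,e_N}$ removes the dependence on the scaling of the weight $4$ generator.

The presentation of \cite{KL} degenerates at $c=0,1,\frac12,-24,-\frac{22}5$, and we call these central charges \emph{degenerate}. If $c$ is nonconstant on $\ell_a$, let $Z_a$ be the closure of the image of $\ell_a$ in the $(c,\lambda)$-plane.

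\begin{mainthm}[Theorem \ref{thm:curves}]\label{mt3}
Let $(c,\lambda)\in\C^2$, with $c$ not degenerate. Then $\Wev(c,\lambda)$ is non-simple if and only if $(c,\lambda)$ lies on some $Z_a$. In that case the lowest weight of the maximal ideal is the minimum of $\frac12a_1a_2a_3$ over all such labels $a$.
\end{mainthm}

This proves the completeness conjecture of \cite{Pr} and \cite[\S6.3]{CL2}. Theorem \ref{thm:main} also determines all ideals along these curves.

\subsection{Earlier work}
The list of truncation curves, and a formula for their first singular weights, were conjectured in \cite{Pr} from computations up to weight $12$. Within the range of labels of \cite{CL2}, the dualities were lifted to the $\cW$-superalgebras themselves in \cite{CLNS}. In type $A$, triality is known when one label is zero \cite{CL1}, and the general case is recorded as open in \cite[Conj.~2.2]{CKLSS}.

We use \cite{CL2} as an input, for two of its eight families. The large level limit comes from \cite{CL1}. We interpolate in the superdimension of $U$, in the spirit of Deligne's categories; see \cite{E}, and \cite{Ri,Ze} for vertex algebras. Our chain of ideals is analogous to the composition series in \cite{FK} and to the chain of tensor ideals in \cite{Co}. Playing a Jantzen filtration against a degree bound is the classical method for determinant formulas. Here it also supplies the comparison of integral forms on which triality depends.

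We do not treat type $A$. We also do not prove Main Theorem \ref{mt1} at rational $\psi$, where a coset can be larger than the specialization of the generic one.

\subsection{Outline}
Section \ref{sec:VA} contains background. In Section \ref{sec:hook} we define the cosets and interpolate them. Section \ref{sec:main} states the main result in full. In Section \ref{sec:limit} we classify ideals by passing to the large level limit. Main Theorems \ref{mt1} and \ref{mt2} are proved in Section \ref{sec:proof}, and Main Theorem \ref{mt3} in Section \ref{sec:curves}.

\section{Vertex algebras}\label{sec:VA}

A one-parameter vertex algebra means a vertex algebra over $\C(\psi)$. We write $V[N]$ for the subspace of weight $N$. If $V$ is conformal and $\Z_{\geq0}$-graded, $V[0]$ is spanned by the vacuum and $V[1]=0$, then $V$ has a unique invariant bilinear form with $(\mathbf 1,\mathbf 1)=1$. Over a field, its radical is the maximal ideal \cite{Li1}. In \cite{KL} the form $u_{(2N-1)}u'$ on $V[N]$ is used instead. The spaces of $i$-th derivatives of quasi-primary vectors are orthogonal for both forms, and on each of them the forms differ by a nonzero rational factor. So their determinants agree up to a constant.

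\begin{lemma}\label{lem:proj}
Let $V$ be a simple conformal vertex algebra. Let $C$ be a subalgebra having a complement $V'$ which is stable under $\partial$ and the modes of $C$. Then $C$ is simple.
\end{lemma}

\begin{proof}
For $0\neq u\in C$, the vectors $x_{(n)}u$ with $x\in V$ span $V$. By skew-symmetry, $x_{(n)}u\in V'$ for $x\in V'$. Hence those with $x\in C$ span $C$.
\end{proof}

\subsection{The even spin $\cW_\infty$-algebra}
By \cite{KL}, $\Wev(c,\lambda)$ is freely generated over $\C[c,\lambda]$ by a conformal vector $W^2=L$, a primary field $W^4$, and the fields $W^{2j}=W^4_{(1)}W^{2j-2}$ for $j\geq3$. Moreover $\det_N\neq0$ for all $N$. Set
$$\F=\C(\psi,\eta),\qquad \cW_\F=\F\otimes_{\C[c,\lambda]}\Wev(c,\lambda),$$
using \eqref{eq:clambda}. We regard $(\psi,\eta)$ as affine coordinates on the projective plane of points $[\eta:h_1:h_2:h_3]$ with $\sum h_i=0$. The group $S_3$ permutes the $h_i$ and fixes $c$ and $\lambda$, so it acts semilinearly on $\cW_\F$. A permutation $\pi$ takes $\ell_a$ to $\ell_{\pi a}$. The transpositions $(12)$, $(13)$, $(23)$ send $\psi$ to $\psi'$, $\psi''$, $1-\psi$.

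An \emph{integer line} is a line $\eta=r+s\psi$ with $r,s\in\Z$. The line $\ell_a$ is of this form, with slope $s=a_3-a_2$. The labels on a given integer line are
\begin{equation}\label{eq:labels}
a^i=a^0+(2i,2i,2i),\qquad i\geq0,
\end{equation}
for a unique label $a^0$ having an entry at most $2$. For an irreducible curve $Z$, we write $\cO_Z\subset\F$ for its local ring.

Let $X=\,:\!LL\!:-\frac3{10}\partial^2L$. It is quasi-primary, and $L_2X=\frac{5c+22}5L$ and $(X,X)=\frac{c(5c+22)}{10}$. Its mode $X_{(3)}$ acts on primary vectors of weight $4$ by $\frac{84}5$. For a primary vector $w$ of weight $4$, define $\beta(w)$ and $\gamma(w)$ by
$$w_{(7)}w=\beta(w)\mathbf 1,\qquad w_{(3)}w\equiv\gamma(w)\,w\mod\langle\partial^2L,X\rangle.$$
They are homogeneous in $w$, of degrees $2$ and $1$. We call $w\in\cW_\F$ \emph{normalized along} a line $\ell$ if $\beta(w)$ and $\gamma(w)$ lie in $\cO_\ell$ and at least one of them is a unit. This determines $w$ up to a unit.

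For $v\in\cW_\F[4]$, the \emph{PBW monomials of $v$} are the PBW monomials in $L$ and the fields $(v_{(1)})^{j-2}v$, $j\geq2$. Let $D_N(v)$ be their Gram determinant in weight $N$.

\begin{lemma}\label{lem:scale}
If $v\equiv\xi W^4$ modulo $\langle\partial^2L,X\rangle$, then $D_N(v)=\xi^{2e_N}\det_N$. Hence for $\xi\neq0$, the ratio $\rho_N=D_N(v)/D_4(v)^{e_N}$ is independent of $v$ and is $S_3$-invariant.
\end{lemma}

\begin{proof}
Let $F^p$ be Li's filtration by the number of derivatives \cite{Li2}. It satisfies $F^p{}_{(n)}F^q\subseteq F^{p+q-n}$ for $n\geq0$. All generators have even weight, so $F^0=F^1$ in odd weight and $F^1=F^2$ in even weight. Therefore the product ${}_{(1)}$ descends to a symmetric operation on $F^0/F^1=\F[L,W^4,\dots]$. In the identity
$$x_{(1)}(:\!yz\!:)=\ :\!(x_{(1)}y)z\!:+:\!y(x_{(1)}z)\!:+(x_{(0)}y)_{(0)}z$$
the last term lies in $F^1$ when $x,y$ have even weight. So this operation is a biderivation. By induction, $(v_{(1)})^{j-2}v\equiv\xi^{j-1}W^{2j}$ modulo $F^1$ and products of generators. The change of PBW basis is thus triangular, with determinant $\xi^{e_N}$. Finally, $e_4=1$.
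\end{proof}

Let $g_N(i)$ be the number of factors $\partial^sW^{2j}$ with $2j>|i|$ in the list defining $r_N$. A factor is counted for $4j-1$ integers $i$. Therefore
\begin{equation}\label{eq:g}
g_N(0)=g_N(\pm1)=r_N,\qquad \sum_{i\in\Z}g_N(i)=4e_N+3r_N.
\end{equation}

\subsection{Invariant theory}\label{sec:inv}
Fix $\epsilon=\pm1$. An \emph{orthosymplectic space} $U$ is a finite-dimensional superspace with a nondegenerate even form, which is supersymmetric if $\epsilon=1$ and super skew-symmetric if $\epsilon=-1$. Write $G=\mathrm{OSp}(U)$ and $\dim U=(u_0|u_1)$.

Let $E=\C[\partial]$. Let $P$ be the symmetric algebra of $S^2E$ if $\epsilon=1$, and of $\bigwedge^2E$ if $\epsilon=-1$. Then $P=\bigoplus_\mu S_\mu E$. The sum runs over partitions with even rows if $\epsilon=1$, and with even columns if $\epsilon=-1$. We tile these partitions by horizontal, respectively vertical, dominoes. The \emph{position} of a domino is the pair (row, column) of its first box. We need two known results.

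\begin{enumerate}
\item[(I1)] \cite{S,LZ} The $G$-invariants in tensor powers of $U$ are spanned by Brauer diagrams. The resulting surjection $P\to S(U\otimes E)^G$ has kernel
$$P_U=\bigoplus S_\mu E,\qquad \mu\text{ containing the box }(u_0+1,u_1+1).$$
In particular, the diagrams with a given number of strands are linearly independent when $\dim U$ is large.
\item[(I2)] \cite{Ab,AD} The ideal of the ring $P$ generated by $S_\mu E$ is $\bigoplus_{\nu\supseteq\mu}S_\nu E$.
\end{enumerate}

The rule $U\mapsto(u_0+1,u_1+1)$ is a bijection from isomorphism classes of orthosymplectic spaces to positions of dominoes.

\section{Hook-type $\cW$-superalgebras}\label{sec:hook}

Fix $d\geq0$, and put $\epsilon=(-1)^{d-1}$ and $m=\lfloor d/2\rfloor$. Regard $\C^d$ as the even irreducible module for an $\mathfrak{sl}_2$-triple containing $e$ and $f$, with its invariant form. For an orthosymplectic space $U$ with $\sdim U=\delta$, we have
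$$\gg=\osp(U\oplus\C^d)=\ga\oplus\gb\oplus(U\otimes\C^d),\qquad \ga=\osp(U),$$
where $\gb$ is $\mathfrak{so}_d$ or $\mathfrak{sp}_d$. We use the form $\frac12\mathrm{str}(xy)$, so that $\psi=k+\delta+d-2\epsilon$.

For $d\geq1$ let $\cW^\psi(U,d)=\cW^k(\gg,f)$, with the Dynkin grading. By \cite[Thms.~2.1 and 4.1]{KW}, it is freely generated by:
\begin{itemize}
\item currents for $\ga$ of level $k+d-1$, that is, of shifted level $\psi-1$;
\item $m$ fields of weights $2,4,\dots,2m$, corresponding to $\gb^f$;
\item a copy of $U$ in weight $\frac{d+1}2$.
\end{itemize}
For $d=0$ let $\cW^\psi(U,0)=V^k(\ga)\otimes\cF(U)$, where $\cF(U)$ is the free field algebra on $U$ in weight $\frac12$. With the diagonal currents, it has the same description. We define
$$\cC^\psi(U,d)=\Com\big(V^{k+d-1}(\ga),\cW^\psi(U,d)\big)^G.$$
This is $\cY^\psi(a)$ when $U$ is given by \eqref{eq:U}. The line $\ell_a$ then has equation
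\begin{equation}\label{eq:eta}
\eta=d(\psi-1)-\delta+\epsilon.
\end{equation}
For fixed $d$, we use \eqref{eq:eta} to identify $\F$ with $\C(\psi,\delta)$.

We will use the following result, which consists of Cases 2B and 1C of \cite{CL2}.

\begin{thm}[{\cite[\S6 and Appendix A]{CL2}}]\label{thm:CL}
Let $U$ be purely odd of dimension at least $2$, and of odd dimension if $d$ is even. For generic $\psi$, the algebra $\cC^\psi(U,d)$ is a quotient of $\Wev(c,\lambda)$, with $c,\lambda$ given by \eqref{eq:clambda} and \eqref{eq:eta}.
\end{thm}

To match the formulas, note that in Case 2B the parameter of \cite{CL2} is our $\psi/2$. The polynomials called $2f$, $g$ and $2h$ in \cite[(A.1)]{CL2} then become
$$\eta^5+20\sigma_2\eta^3-91\sigma_3\eta^2+19\sigma_2^2\eta-49\sigma_2\sigma_3,\qquad \eta^2+7\sigma_2,\qquad 5\eta^3+5\sigma_2\eta+49\sigma_3.$$
The three linear factors in the denominator of $\lambda$ have product $\frac12\prod(\eta-h_i)$. Substituting $\eta^3+\sigma_2\eta=(2c-1)\sigma_3$ gives \eqref{eq:clambda}. Case 1C follows from Case 2B by the half-integer shift in \cite[Thm.~6.2]{CL2}.

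\subsection{Uniform generators}
A \emph{tensor space} is a finite direct sum of Schur functors of $U$, possibly with shifted parity. A family of maps between tensor spaces, depending on $U$ and $\psi$, is \emph{diagrammatic} if it is given by a fixed linear combination of Brauer diagrams with coefficients in $\C[\psi,\delta]$. By (I1), this combination is unique.

Let $\cB$ be the polynomial algebra on the $m$ fields of weights $2,\dots,2m$ and their derivatives, and let $M=\cB\otimes S(U\otimes E)$. Let
$$\mathrm{Mi}\colon\cW^\psi(U,d)\to V(\gg_0)\otimes\cF(\gg_{1/2})$$
be the Miura map. Here $V(\gg_0)$ is an affine algebra whose level is $\psi(\,\cdot\,|\,\cdot\,)$ plus a constant form. For $d\leq1$ this map is the identity, with $\gg_{1/2}=U$ when $d=0$. Write $J^v$ for the generator of the target attached to $v\in\gg_0\oplus\gg_{1/2}$.

\begin{lemma}\label{lem:gen}
There are free generators $K^v$ of $\cW^\psi(U,d)$, depending $G$-equivariantly on $v\in\ga\oplus\gb^f\oplus U$ and equal to the currents for $v\in\ga$, with the following properties.
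\begin{enumerate}
\item Identify $\cW^\psi(U,d)$ with $S(\ga\otimes E)\otimes M$ by symmetrizing the creation modes in each factor. Then all products are diagrammatic.
\item In $\mathrm{Mi}(K^v)$, the coefficient of a monomial with $s$ derivatives is a polynomial in $\psi$ of degree at most $s$.
\item If $K^v$ has weight $\Delta$ and $s=\lceil\Delta\rceil-1$, then the coefficient of $\psi^s$ in the linear part of $\mathrm{Mi}(K^v)$ is a nonzero multiple of $\partial^sJ^{(\ad e)^sv}$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is clear for $d\leq1$, so let $d\geq2$. By \cite[\S4]{KW}, $\cW^\psi(U,d)$ is the kernel of a differential $Q$ in ghost number zero of a complex $C$. This complex is freely generated by currents $J^v$ for $v\in\gg_{\leq0}$, neutral fields $J^v$ for $v\in\gg_{1/2}$, and ghosts $\varphi^v$ for $v\in\gg_{<0}\cong\gg_{>0}^*$. The Miura map kills $J^v$ for $v\in\gg_{<0}$.

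The OPEs of the generators are linear, and $k$ occurs only in the second order pole of two currents. Up to signs,
$$QJ^v=\varphi^{[f,v]}+k\,\partial\varphi^v+\cdots,$$
where $\varphi^v=0$ for $v\in\gg_{\geq0}$. The omitted terms, and also $Q\varphi^v$, are independent of $k$. They are derivatives of ghosts, or quadratic terms containing a ghost.

Symmetrization identifies $C$ with a free supercommutative differential algebra. Its weight spaces are tensor spaces. The products and $Q$ are diagrammatic, being built from the bracket, the form and supertraces.

Order monomials first by the number of derivatives and then by the number of factors. Count a mode $x_{(n)}$ as having $-n-1$ derivatives. Each commutator of modes raises this count by at least one, and by two if it produces $k$. Hence $Q=Q_0+Q'$, where $Q'$ strictly raises the order and $Q_0$ is the Koszul differential $J^v\mapsto\pm\varphi^{[f,v]}$.

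The splitting $\gg_{\leq1/2}=\gg^f\oplus[e,\gg_{<0}]$ gives the usual Koszul homotopy $H$. It is diagrammatic, it preserves the order, and $Q_0H+HQ_0=1$ in positive ghost number. The operator $HQ'$ is nilpotent in each weight. For $v\in\gg^f$ put
$$K^v=(1+HQ')^{-1}J^v,\qquad Y=QK^v.$$
From $K^v=J^v-HQ'K^v$ we obtain $Y=HQ_0Q'K^v=HQ_0Y=-HQ'Y$. So $Y=0$.

Let $\mathrm{pr}$ be the projection of $C$ onto the monomials in the $J^v$ with $v\in\gg^f$. Composing the PBW map of the $K^v$ with $\mathrm{pr}$ gives the identity plus terms of higher order, so the composite has a diagrammatic inverse. Comparing characters, the $K^v$ freely generate $\cW^\psi(U,d)$, and $\mathrm{pr}$ is injective on this algebra. It follows that $K^v$ is the current for $v\in\ga$, and that (1) holds.

The operator $Q$ has degree at most one in $k$, and its $k$-linear part raises the number of derivatives. This gives (2), already for $K^v$ itself.

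For (3), let $k^s\partial^sJ^{v_s}$ be the terms of $K^v$ that are linear and have the largest degree allowed by (2). A matrix entry of $Q$ that lowers the number of factors adds at least one derivative, and at least two if it involves $k$. So only linear terms contribute to the coefficient of $k^s\partial^s\varphi$ in $QK^v=0$. This gives $[f,v_s]=\pm v_{s-1}$ as long as $v_{s-1}\in\gg_{<0}$. We have $v_0=v$, and $v_s\in[e,\gg]$ for $s\geq1$ by the choice of $H$. Thus $v_s$ is a nonzero multiple of $(\ad e)^sv$.
\end{proof}

\subsection{Affine cosets}
Let $\cW^+$ be the span of the images of the modes $K^x_{(-n)}$, for $x\in\ga$ and $n>0$. Then $\cW^\psi(U,d)=M\oplus\cW^+$ as $G$-modules. Let $\Sigma$ be $2(\psi-1)$ times the Sugawara operator $L_0^{\ga}$. Explicitly, with dual bases of $\ga$,
$$\Sigma=\Omega+2\sum_{n>0}\sum_\alpha K^{x_\alpha}_{(-n)}K^{x^\alpha}_{(n)},\qquad [\Sigma,K^x_{(n)}]=-2n(\psi-1)K^x_{(n)}.$$
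Here $\Omega$ is the Casimir operator of $\ga$, which has rational eigenvalues on tensor spaces.

\begin{lemma}\label{lem:coset}
Let $\psi$ be irrational or an indeterminate. Then $\Sigma$ is invertible on $\cW^+$, and $\cC^\psi(U,d)$ is the kernel of $\Sigma$ on $\cW^\psi(U,d)^G$. Projection along $\cW^+$ gives
$$\cC^\psi(U,d)\cong M^G=\cB\otimes P/P_U.$$
\end{lemma}

\begin{proof}
Filter $\cW^\psi(U,d)=U(t^{-1}\ga[t^{-1}])\otimes M$ decreasingly by the weight $i$ of the first factor. On the $i$-th graded piece, $\Sigma$ acts by $2i(\psi-1)+1\otimes\Omega$. So $\Sigma$ is invertible on $\cW^+$, and all its eigenvalues lie in $2(\psi-1)\Z_{\geq0}+\Q$.

On invariants $\Omega=0$, so $\Sigma$ maps them into $(\cW^+)^G$. Hence its kernel on invariants projects isomorphically onto $M^G$. This kernel contains the coset. Conversely, let $\Sigma u=0$ and $n>0$. Then $K^x_{(n)}u$ has eigenvalue $-2n(\psi-1)$, so it vanishes.
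\end{proof}

The space $S^2E$, respectively $\bigwedge^2E$, is a free $\C[\partial]$-module on generators of weights $2m+2,2m+4,\dots$. So $\cB\otimes P$ has the same character as $\Wev(c,\lambda)$. By (I1) and \eqref{eq:U}, $P_U$ is the sum over the partitions containing the rectangle with $a_2$ rows and $a_1$ columns. In terms of Schur functions,
\begin{equation}\label{eq:mN}
\sum_Nm_N(a)q^N=\prod_{j=1}^m\prod_{i\geq2j}\frac1{1-q^i}\ \sum_{\mu}s_\mu\big(q^{\frac{d+1}2},q^{\frac{d+3}2},\dots\big).
\end{equation}
Here $\mu$ contains this rectangle, and has even rows for $d$ odd and even columns for $d$ even. The lowest weight of $P_U$ is
$$a_1\sum_{i=0}^{a_2-1}\Big(\frac{d+1}2+i\Big)=\frac12a_1a_2a_3.$$

Now sum over all $U$ with $d$ fixed. Each $\mu$ is counted once for each of its dominoes, and their number is the polynomial degree of $S_\mu E$ in $P$. The variables of $P$ correspond to the factors $\partial^sW^{2j}$ with $2j>d$. Therefore
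\begin{equation}\label{eq:sum}
\sum_{a_3-a_2=d}m_N(a)=g_N(d).
\end{equation}

\subsection{Interpolation}
Call a point $(\psi,\delta)$ \emph{good} if $\psi\notin\Q$ and $\delta\in\Z$. Let $\cR\subset\F$ be the ring of functions that are regular at all good points.

\begin{prop}\label{prop:interp}
The module $\Lambda_d=\cR\otimes\cB\otimes P$ has the structure of a conformal vertex algebra over $\cR$, with central charge \eqref{eq:clambda}, such that the following holds. For every $U$, and for $\psi$ irrational or an indeterminate, evaluation at $(\psi,\sdim U)$ followed by $\cB\otimes P\to\cB\otimes P/P_U\cong\cC^\psi(U,d)$ is a homomorphism.
\end{prop}

\begin{proof}
Let $A$ be the $\cR$-module of diagrams from the empty object to $S(\ga\otimes E)\otimes M$. It has the form $A=\Lambda_d\oplus A^+$, where $A^+$ corresponds to $\cW^+$. By Lemma \ref{lem:gen}, the products and $\Sigma$ act on $A$. By (I1), the fibre of $A$ at a good point agrees with $\cW^\psi(U,d)^G$ up to any given weight, if $U$ is large with superdimension $\delta$.

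Good points are Zariski dense, so $A$ is a vertex algebra and $\Sigma A\subseteq A^+$. By Lemma \ref{lem:coset}, the determinant of $\Sigma$ on $A^+[N]$ vanishes at no good point. It is therefore a unit of $\cR$, and
$$x\mapsto x-(\Sigma|_{A^+})^{-1}\Sigma x$$
identifies $\Lambda_d$ with $\ker\Sigma$. This kernel is a subalgebra, as can be checked at good points. The compatibility with evaluation follows from Lemma \ref{lem:coset}.

The space $\Lambda_d[2]$ is spanned by a single vector $\omega$, and $\omega_{(1)}\omega=b\omega$. Each coset has a conformal vector, which is nonzero for large $U$. So $b$ is a unit, and $L=2\omega/b$ is conformal. Its central charge is given by Theorem \ref{thm:CL} on a dense set.
\end{proof}

For an integer line $\ell$ of slope $d\geq0$, put $\Lambda_\ell=\cO_\ell\otimes_\cR\Lambda_d$. Let $\bar\Lambda_\ell$ be its reduction to the residue field $\C(\psi)$. With the labels \eqref{eq:labels}, we obtain ideals
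$$\cI_0\supset\cI_1\supset\cdots,\qquad \bar\Lambda_\ell/\cI_i\cong\cY^\psi(a^i).$$
Their lowest weights $\frac12a^i_1a^i_2a^i_3$ are strictly increasing.

\section{Main result}\label{sec:main}

\begin{thm}\label{thm:main}
Let $\ell$ be an integer line.
\begin{enumerate}
\item There is a primary field $w_\ell$ normalized along $\ell$. The $\cO_\ell$-span of its PBW monomials is a vertex subalgebra $\cW_\ell\subset\cW_\F$.
\item The nonzero proper ideals of the reduction $\bar\cW_\ell$ form a chain, indexed by the labels $a$ with $\ell_a=\ell$. The ideal indexed by $a$ has lowest weight $\frac12a_1a_2a_3$, and the quotient by it is $\cY^\psi(a)$.
\item For all labels $a$ and all $\pi\in S_3$, we have $\cY^\psi(a)\cong\cY^{\pi(\psi)}(\pi a)$ as one-parameter vertex algebras.
\item The isomorphism in \textup{(3)} holds at every $\psi\in\C\setminus\Q$.
\end{enumerate}
\end{thm}

\subsection{Special cases}
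The algebras $\cC_{iX}(n,m)$ of \cite{CL2} have the labels below. The level parameter used there is our $\psi$ for $i=1$ and our $\psi/2$ for $i=2$.
$$\begin{array}{c|l|l}
X& i=1& i=2\\ \hline
B&(2,\,2n+2,\,2n+2m+3)&(2n+2,\,2,\,2m+2)\\
C&(2n+2,\,1,\,2m+2)&(1,\,2n+2,\,2n+2m+2)\\
D&(2,\,2n+1,\,2n+2m+2)&(2n+1,\,2,\,2m+2)\\
O&(2n+2,\,2,\,2m+3)&(2,\,2n+2,\,2n+2m+2)
\end{array}$$
These are exactly the labels with $a_2\leq a_3$ and an entry at most $2$. By Theorem \ref{thm:main}(2), they are the ones for which the one-parameter algebra is simple.

For a new example, take $a=(2n+1,2n+2,2n+2)$ with $n\geq1$, and $\pi=(12)$. Normalize the forms by the orthogonal subalgebras, and let $\cF$ consist of $2n$ free fermions and $n$ $\beta\gamma$-systems. If $k$ is irrational and $(2-k)(l-1)=1$, then
\begin{multline*}
\Com\big(V^{k+1}(\osp_{2n|2n}),V^k(\osp_{2n|2n})\otimes\cF\big)^{\Z_2}\\
\cong\Com\big(V^l(\osp_{2n|2n}),V^l(\osp_{2n+1|2n})\big)^{\Z_2}.
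\end{multline*}

\subsection{Sketch of proof}
All the families $\Lambda_d$ become isomorphic to $\cW_\F$ over $\F$. The difficulty is to show that they give the same integral form along a line. The chain of ideals gives a lower bound for the order of $D_N(w_\ell)$ along $\ell$. This bound is strict unless $\Lambda_\ell$ is spanned by the PBW monomials of $w_\ell$. The sum of the lower bounds over all lines turns out to equal an upper bound coming from $\cW^k(\mathfrak{sp}_{2n})$. So all the bounds are attained, and both triality and the determinant formula follow.

\section{Large level limits}\label{sec:limit}

Fix $U$ and $d$, and adjoin $\psi^{1/2}$. Let $\cO_\infty$ be the local ring of $\C[\psi^{-1/2}]$ at $\psi^{-1/2}=0$. Rescale the currents of $V(\gg_0)$ by $\psi^{-1/2}$. This gives an $\cO_\infty$-form of the target of $\mathrm{Mi}$, whose reduction is a free field algebra.

Rescale a generator $K^v$ of weight $\Delta$ by $\psi^{1/2-\Delta}$. By Lemma \ref{lem:gen}(2), a monomial with $r$ factors in its Miura image then has coefficient $O(\psi^{(1-r)/2})$. By Lemma \ref{lem:gen}(3), the image tends to a nonzero multiple of $\partial^sJ^{(\ad e)^sv}$.

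The PBW monomials in these limits are linearly independent. So the $\cO_\infty$-span $\cL$ of the PBW monomials in the rescaled generators is the full preimage of the above $\cO_\infty$-form. In particular $\cL$ is closed under products. As in \cite[\S3]{CL1}, its reduction is
$$\mathcal H(\ga)\otimes\cB\otimes\cF_d(U).$$
Here $\mathcal H(\ga)$ is a Heisenberg superalgebra, $\cB$ is now a free field algebra with nondegenerate pairing, and $\cF_d(U)$ is generated by $U$ with $u(z)u'(w)\sim(u,u')(z-w)^{-d-1}$.

For a graded subspace $T$, let $\lim T$ be the reduction of $T\cap\cL$. It has the same character as $T$. The limit of the coset is $G$-invariant and commutes with $\mathcal H(\ga)$. Comparing characters by Lemma \ref{lem:coset}, we obtain
$$\lim\cC^\psi(U,d)=\cB\otimes\cF_d(U)^G=\cB\otimes P/P_U.$$
The limit of an ideal is an ideal.

\subsection{Ideals}

\begin{lemma}\label{lem:freeideal}
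Every proper ideal of $\cB\otimes\cF_d(U)^G$ has the form $\cB\otimes P_{U'}/P_U$, where $\sdim U'=\sdim U$.
\end{lemma}

\begin{proof}
Since $\cB$ is an irreducible Fock module, the ideal is $\cB\otimes I/P_U$, where $I/P_U$ is an ideal of $\cF_d(U)^G$.

Let $u_i,u^i$ be dual bases of $U$. A mode of $\sum_i:\!(\partial^pu_i)u^i\!:$ is a sum of the operators $\sum_i:\!u_{i(r)}u^i_{(s)}\!:$ with $r+s$ fixed. The coefficients are given by a polynomial of degree $p$ in $r$. Only finitely many of these operators act nontrivially on a given vector. By Vandermonde, each of them preserves the ideal.

These operators include the multiplications by the variables of $P$, the matrix units of $\mathfrak{gl}(E)$, and the contractions given by two annihilation modes. The first two kinds show that $I=\bigoplus_{\mu\in\mathcal X}S_\mu E$, where $\mathcal X$ is closed under inclusion upwards, by (I2).

A contraction acts on a monomial of $P$ either within one variable, producing a loop, or on two different variables. So it is induced by an operator $\delta D+D'$ on $P$. Here $D$ is a nonzero multiple of a partial derivative, and neither $D$ nor $D'$ depends on $U$.

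Let $\nu$ be obtained from $\mu$ by removing a domino in position $(i,j)$. Let $U''$ have dimension $(i-1|j-1)$. Then $P_{U''}$ is stable under $(i-j)D+D'$, and it contains $S_\mu E$ but not $S_\nu E$. So this operator has zero component from $S_\mu E$ to $S_\nu E$. The corresponding component of $\delta D+D'$ is therefore $\delta-i+j$ times that of $D$. The latter is nonzero for some $D$, by (I2) and the adjointness of derivatives and multiplications. Hence $\mu\in\mathcal X$ implies $\nu\in\mathcal X$, unless $i-j=\delta$.

Distinct removable dominoes of a partition have distinct values of $i-j$. So a minimal element of $\mathcal X$ is a rectangle whose corner domino satisfies $i-j=\delta$. These rectangles are nested. Thus $\mathcal X$ has a unique minimal element, and $I=P_{U'}$.
\end{proof}

\begin{prop}\label{prop:chain}
The nonzero proper ideals of $\bar\Lambda_\ell$ are exactly the $\cI_i$.
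\end{prop}

\begin{proof}
By Lemma \ref{lem:freeideal}, every proper ideal of $\bar\Lambda_\ell/\cI_r$ has the character of some $\cI_i/\cI_r$. So the character of an ideal is determined by its lowest weight. Two ideals with the same lowest weight then have the same character as their sum, and hence coincide.

Now let $\cI$ be a nonzero proper ideal of $\bar\Lambda_\ell$. For all large $r$ we get $\cI+\cI_r=\cI_i$, where $i$ is determined by the lowest weight of $\cI$. The lowest weight of $\cI_r$ tends to infinity, so $\cI=\cI_i$.
\end{proof}

\subsection{The weight four field}

\begin{lemma}\label{lem:four}
Let $\ell$ be an integer line of slope $d\geq0$. Then $\Lambda_\ell[4]$ has a basis $\partial^2L,X,w$, where $w$ is primary and at least one of $\beta(w),\gamma(w)$ is a unit. If $d\leq1$, then $\gamma(w)$ is a unit.
\end{lemma}

\begin{proof}
Choose $U$ so large that $\bar\Lambda_\ell$ and $\cC^\psi(U,d)$ agree in weights up to $4$. Below we write invariant bilinears as for a single fermion $\phi$ or boson $J$, with contraction of indices understood. The computations involve only single contractions, so they do not depend on $U$.

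\emph{Case $d\leq1$.} The conformal vector tends to the quadratic conformal vector of $\cF_d(U)$. Its central charge $c_\infty$ is $-\delta/2$ for $d=0$ and $\delta$ for $d=1$. In the limit, $\partial^2L$ and $X$ form a basis of weight $4$ together with a quasi-primary bilinear $v$. The table gives $v$, the eigenvalue of $v_{(3)}$ on a creation mode, and the constants defined by $L_2v=xL$ and $v_{(3)}v\equiv yv$ modulo $\partial^2L$.
$$\begin{array}{c|c|c|c|c}
d&v&\text{eigenvalue}&x&y\\ \hline
0&\phi_{-7/2}\phi_{-1/2}-3\phi_{-5/2}\phi_{-3/2}&\frac16(20r^3+7r)\ \text{ on }\phi_{-r}&14&76\\[2pt]
1&J_{-3}J_{-1}-\frac34J_{-2}^2&\frac12(5n^3+n)\ \text{ on }J_{-n}&6&54
\end{array}$$
To obtain $y$, use that $\partial^2L$ is proportional to $3\phi_{-7/2}\phi_{-1/2}+\phi_{-5/2}\phi_{-3/2}$, respectively $2J_{-3}J_{-1}+J_{-2}^2$.

Since $5c_\infty+22\neq0$, the vector $v-\frac{5x}{5c_\infty+22}X$ is primary. Its invariant $\gamma$ is $y-\frac{168x}{5c_\infty+22}$, which equals
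$$\frac{20(19c_\infty-34)}{5c_\infty+22}\quad(d=0),\qquad\frac{90(3c_\infty+2)}{5c_\infty+22}\quad(d=1).$$
This is nonzero because $c_\infty\in\frac12\Z$. Hence $\partial^2L$ and $X$ are independent in $\bar\Lambda_\ell$, and $5c+22$ is a unit of $\cO_\ell$. So there is a primary $w$ completing the basis, and $\gamma(w)$ is a unit.

\emph{Case $d\geq2$.} Now $c$ is nonconstant on $\ell$. The form is thus unimodular on the span of $\partial^2L$ and $X$, and we let $w$ span the orthogonal complement.

Suppose that $\beta(w)$ is not a unit. Then the reduction of $w$ lies in the maximal ideal $\cI_0$. So $a^0_1a^0_2a^0_3\leq8$, which forces $a^0=(1,2,4)$ or $(2,1,4)$. The space $\cI_0[4]$ is spanned by $w$. Its limit is spanned by $v=\,:\!\partial^2\phi\,\partial\phi\!:$ for $d=2$, and by $v=\,:\!\partial J\,\partial J\!:$ for $d=3$.

The mode $v_{(3)}$ has eigenvalue $-2r(r^2-\frac14)$ on $\phi_{-r}$, respectively $-2n(n^2-1)$ on $J_{-n}$. So $v_{(3)}v=-36v$, respectively $-24v$. Therefore $w_{(3)}w$ is a nonzero element of $\cI_0[4]$, and $\gamma(w)$ is a unit.
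\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Step 1: The generic fibre}

\begin{prop}\label{prop:generic}
For every $d\geq0$, we have $\F\otimes_\cR\Lambda_d\cong\cW_\F$.
\end{prop}

\begin{proof}
Fix $N$. Consider the points $(\psi,\delta)$ in Theorem \ref{thm:CL} with $U$ large. They are Zariski dense. At each of them, the surjection of that theorem identifies $\Wev(c,\lambda)$ with the fibre of $\Lambda_d$ in weights up to $N$, since the characters agree.

Taking $d=0$ and using Lemma \ref{lem:four}, we see that $\gamma(W^4)\neq0$ in $\F$. Then $\gamma$ is also nonzero on the primary field of weight $4$ in $\F\otimes\Lambda_d$, for every $d$. Scale the primary fields on both sides so that $\gamma=1$. Define an $\F$-linear map which matches their PBW monomials. On a dense set of points it specializes to the above identifications. It is therefore bijective and preserves all products.
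\end{proof}

From now on we regard $\Lambda_d$ as a subalgebra of $\cW_\F$. Lemma \ref{lem:four} provides a normalized field $w_\ell$ for each integer line of nonnegative slope. The transposition $(23)$ provides one for the other lines. The integer
$$o_N(\ell)=\ord_\ell D_N(w_\ell)\geq0$$
is independent of the choice of $w_\ell$. Consequently $o_N(\pi\ell)=o_N(\ell)$ for all $\pi\in S_3$.

\subsection{Step 2: A lower bound}

\begin{prop}\label{prop:lower}
If $\ell$ has nonnegative slope, then $o_N(\ell)\geq\sum_{i\geq0}m_N(a^i)$. If equality holds, then the PBW monomials of $w_\ell$ form a basis of $\Lambda_\ell[N]$.
\end{prop}

\begin{proof}
Let $t$ be a uniformizer of $\cO_\ell$. Let $\cJ^i$ be the image in $\bar\Lambda_\ell$ of
$$\{u\in\Lambda_\ell:\ (u,\Lambda_\ell)\subseteq t^i\cO_\ell\}.$$
This is the Jantzen filtration. Each $\cJ^i$ is an ideal, and $t^{-i}(\ ,\ )$ induces an invariant form on it with radical $\cJ^{i+1}$. The determinant of the form on $\Lambda_\ell[N]$ has order $\sum_{i\geq1}\dim\cJ^i[N]$.

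Put $\cI_{-1}=\bar\Lambda_\ell$. We show by induction that $\cJ^i\supseteq\cI_{i-1}$, the case $i=0$ being clear. If this holds for $i$, then $\cJ^i=\cI_s$ for some $s\leq i-1$, by Proposition \ref{prop:chain}. The orthogonal complement of $\cI_{s+1}$ in $\cJ^i$ is an ideal. It contains the lowest weight space of $\cI_s$, so it equals $\cI_s$ by the same proposition. Hence $\cJ^{i+1}\supseteq\cI_{s+1}\supseteq\cI_i$.

The determinant therefore has order at least $\sum_{i\geq0}\dim\cI_i[N]=\sum_{i\geq0}m_N(a^i)$. The PBW monomials of $w_\ell$ span a sublattice of $\Lambda_\ell[N]$. So $o_N(\ell)$ exceeds the order of the determinant by twice the length of the quotient.
\end{proof}

Combining this with \eqref{eq:sum} and the $S_3$-invariance of $o_N$, we obtain for each $i\in\Z$
\begin{equation}\label{eq:lower}
\sum_{\ell=\ell_a:\ a_2-a_1=i}o_N(\ell)\geq g_N(i),
\end{equation}
where each line is counted once.

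\subsection{Step 3: An upper bound}
Fix $N\geq4$, and let $2n\geq N$. For $d=2n$ and $U=0$ the coset is $\cW^k(\mathfrak{sp}_{2n})$, and its line is
$$\ell^{(n)}:\quad\eta+1=2n(\psi-1).$$
This algebra agrees with $\bar\Lambda_{\ell^{(n)}}$ in weights up to $N$. Its generators $K^2,K^4,\dots$ from Lemma \ref{lem:gen} are free generators over $\C[\psi]$. The conformal vector is a nonzero constant times $\psi^{-1}K^2$. Put $v=\psi^{-2}K^4$, and let $D_N^{(n)}(\psi)$ be the Gram determinant of the PBW monomials of $v$ in weight $N$.

\begin{lemma}\label{lem:degree}
$D_N^{(n)}$ is a Laurent polynomial in $\psi$, with exponents of absolute value at most $t_N=2e_N+r_N$.
\end{lemma}

\begin{proof}
The target of the Miura map is a Heisenberg algebra of level $\psi$. After rescaling its currents by $\psi^{-1/2}$, the products no longer depend on $\psi$. Call an element \emph{balanced} if the coefficient of each monomial with $s$ derivatives lies in the span of the $\psi^{i/2}$ with $|i|\leq s$. By Lemma \ref{lem:gen}(2), $L$ and $v$ are balanced.

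Take two monomials with $s$ and $s'$ derivatives. In their ${}_{(1)}$-product, a term with $p\geq1$ contractions has $s+s'+2p-2\geq s+s'$ derivatives. So all the fields $(v_{(1)})^{j-2}v$ are balanced.

A nonconstant monomial of weight $2j$ has at most $2j-1$ derivatives. Hence each factor of weight $2j$ in a PBW monomial contributes exponents of absolute value at most $(2j-1)/2$. Compute the determinant with the form $u_{(2N-1)}u'$. Each PBW monomial indexes one row and one column, so the exponents are bounded by $\sum(2j-1)=2e_N+r_N$.
\end{proof}

All the lines $\ell^{(n)}$ pass through the point $(\psi,\eta)=(1,-1)$. The line $\ell_a$ passes through this point if and only if $a_2-a_1=1$.

\begin{lemma}\label{lem:cross}
Let $\ell$ be an integer line which avoids $(1,-1)$. For large $n$, the function $D_N^{(n)}$ is nonzero, and it vanishes to order at least $o_N(\ell)$ at the point $p_n=\ell\cap\ell^{(n)}$.
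\end{lemma}

\begin{proof}
The points $p_n$ are distinct. So for large $n$ we have $\psi\neq0,1,\infty$ and $5c+22\neq0$ at $p_n$. Moreover, each of $D_N(w_\ell)$, $D_4(w_\ell)$, $\beta(w_\ell)$, $\gamma(w_\ell)$ is a unit at $p_n$ times a power of the equation of $\ell$.

Lift $v$ to $\Lambda_{\ell^{(n)}}$. Its primary part has the form $\xi w_\ell$ with $\xi\in\F$. The maximal ideal along $\ell^{(n)}$ starts in weight $2n+2$, so $D_4^{(n)}\neq0$. By Lemma \ref{lem:scale}, $\xi$ restricts to a nonzero rational function on $\ell^{(n)}$, and on this line
$$D_N^{(n)}=\xi^{2e_N}D_N(w_\ell).$$

The functions $\xi^2\beta(w_\ell)$ and $\xi\gamma(w_\ell)$ restrict to structure constants of the primary part of $v$ in $\cW^k(\mathfrak{sp}_{2n})$. They are regular wherever $\psi\neq0$ and $5c+22\neq0$. One of $\beta(w_\ell),\gamma(w_\ell)$ is a unit at $p_n$. So the restriction of $\xi$ is regular at $p_n$, and the claim follows.
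\end{proof}

Take any finite set of integer lines avoiding $(1,-1)$. For large $n$, they meet $\ell^{(n)}$ in distinct points with $\psi\neq0$. By Lemma \ref{lem:degree}, $D_N^{(n)}$ has at most $2t_N$ zeros in $\C^\times$. Using \eqref{eq:lower} and \eqref{eq:g}, we conclude that
\begin{equation}\label{eq:squeeze}
2t_N\ \geq\sum_{\ell\,\not\ni\,(1,-1)}o_N(\ell)\ \geq\ \sum_{i\neq1}g_N(i)=4e_N+2r_N=2t_N.
\end{equation}
So \eqref{eq:lower} is an equality for all $i\neq1$. Every $d\geq0$ is of the form $|i|$ with $i\neq1$. Therefore \emph{equality holds in Proposition \ref{prop:lower} for every line of nonnegative slope}.

\subsection{Step 4: Triality and determinants}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)--(3)]
If $\ell$ has nonnegative slope, we have just shown that $\cW_\ell=\Lambda_\ell$. (In weights below $4$ this follows from $\Lambda_d[2]=\cR L$ and $L_1\partial L=4L$.) So (1) holds, and (2) is Proposition \ref{prop:chain}.

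The definition of $\cW_\ell$ involves only $\cW_\F$ and $\ell$. Hence $\pi(\cW_\ell)=\cW_{\pi\ell}$ for all $\pi\in S_3$. Taking $\pi=(23)$ gives (1) and (2) for the remaining lines, by the definition of $\cY^\psi(a)$ for $a_2>a_3$.

A permutation $\pi$ induces a semilinear isomorphism $\bar\cW_{\ell_a}\to\bar\cW_{\ell_{\pi a}}$. It matches the unique ideals of lowest weight $\frac12a_1a_2a_3$ on the two sides. This proves (3).
\end{proof}

\begin{thm}\label{thm:det}
For $N\geq4$, the function $\rho_N=\det_N/\det_4^{\,e_N}$ is a nonzero constant multiple of $\Pi_N/\Pi_4^{\,e_N}$.
\end{thm}

\begin{proof}
By Step 3, the exponent of a line $\ell$ in $\Pi_N$ is $o_N(\ell)$. So $\Pi_N$ is symmetric in the $h_i$. By \eqref{eq:sum} and \eqref{eq:g}, it is homogeneous of degree $4e_N$ in $(\eta,h)$. Hence
$$\Theta=\rho_N\Pi_4^{\,e_N}/\Pi_N$$
is an $S_3$-invariant element of $\F^\times$.

Let $n$ be large. Equality in \eqref{eq:squeeze} accounts for all $2t_N$ possible zeros of $D_N^{(n)}$. So, up to a constant, $D_N^{(n)}$ equals $\psi^{-t_N}$ times the product of the equations of the lines avoiding $(1,-1)$, with exponents $o_N(\ell)$.

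The lines through $(1,-1)$ have total exponent $g_N(1)=r_N$ in $\Pi_N$. On $\ell^{(n)}$ their equations are multiples of $\psi-1$, and $\sigma_3=-\psi(\psi-1)$. Thus $D_N^{(n)}$ is a constant multiple of $\psi^{-2e_N}\Pi_N|_{\ell^{(n)}}$. The same holds for $N=4$. By Lemma \ref{lem:scale}, $\Theta$ is constant on $\ell^{(n)}$.

The lines $\ell^{(n)}$ are level sets of $(\eta+h_1)/h_3$. As $\Theta$ is constant on infinitely many of them, it is a function of $(\eta+h_1)/h_3$ alone. By symmetry it is also a function of $(\eta+h_2)/h_3$ alone. These two functions are algebraically independent, so $\Theta$ is constant.
\end{proof}

\subsection{Step 5: Irrational levels}
Let $p$ be a point with irrational $\psi$ on an integer line $\ell$. Distinct integer lines meet only at rational $\psi$. So an irreducible curve $Z\neq\ell$ through $p$ is not an integer line, and it is not contained in $\{\sigma_3=0\}$. In particular $c$ and all the $\rho_N$ are units of $\cO_Z$, by Theorem \ref{thm:det}.

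\begin{lemma}\label{lem:unimod}
Suppose that $\ell$ has slope $d\geq0$. Then the form on $\cO_Z\otimes\Lambda_d[4]$ is unimodular.
\end{lemma}

\begin{proof}
First let $U$ be purely even of large even dimension $n$, and let $\psi$ be irrational. We claim that $\cC^\psi(U,d)$ is simple.

The algebra $\cW^\psi(U,d)$ is simple. For $d\leq1$ this is standard. For $d\geq2$ it follows from Arakawa's theorem that, for a simple Lie algebra, the reduction $H_f$ of the algebra of chiral differential operators on the group is simple \cite[\S6]{Ar}. At irrational level that algebra decomposes as
$$\bigoplus_\mu H_f(V^k(\mu))\otimes V^{-k-2h^\vee}(\mu^*),$$
where the factors are Weyl modules. Lemma \ref{lem:proj} applies to its subalgebra $\cW^k(\gg,f)\otimes\mathbf 1$. (See \cite{CDN} for related simplicity results.)

The group $G$ is reductive. By Lemma \ref{lem:coset}, the sum of $\cW^+$ and the nontrivial isotypic components is a complement to the coset. Applying Lemma \ref{lem:proj} again proves the claim.

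So the determinant of $\Lambda_d[4]$, which lies in $\cR$, is nonzero at $(\psi,n)$ for all irrational $\psi$ and all large even $n$. Suppose that it vanishes on $Z$, and let $F(\psi,\delta)$ be an irreducible equation of $Z$. Since $Z\neq\ell$, the polynomial $F$ involves $\psi$. For large even $n$, all roots of $F(\psi,n)$ are rational.

Divide $F$ by its leading coefficient in $\psi$. The resulting coefficients take rational values at infinitely many integers, so they lie in $\Q(\delta)$. We may thus assume that $F\in\Q[\psi,\delta]$. By Hilbert's irreducibility theorem, $F$ has degree one in $\psi$. So $F=F_1(\delta)\psi-F_0(\delta)$ with $F_0,F_1\in\Q[\delta]$ coprime. Such a polynomial does not vanish at the good point $p$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:unique}
There is at most one graded $\cO_Z$-lattice $\Lambda\subset\cW_\F$ which is a vertex subalgebra, contains $L$, and is unimodular in weight $4$.
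\end{lemma}

\begin{proof}
The norm of $\partial^2L$ is a unit. So $\Lambda[4]=\cO_Z\partial^2L\oplus T$, where $T$ is a unimodular lattice in the two-dimensional space of quasi-primary vectors, and $X\in T$.

If $5c+22$ is a unit, then $T$ is spanned by $X$ and a primary vector of unit norm. This determines $T$.

Otherwise $5c+22$ is a uniformizer, because the cubic $5\eta^3+5\sigma_2\eta+49\sigma_3$ is squarefree, as one sees by setting $\psi=0$. Then $(X,X)$ has order one. So $X$ is primitive in $T$, and $(X,\cdot)\colon T\to\cO_Z$ is surjective.

Let $\mathrm{tr}(u)$ be the trace of $u_{(3)}$ on $\cW_\F[4]$. It is integral on $T$. The trace $\mathrm{tr}(X)$ is a polynomial in $c$. The primary vector contributes $\frac{84}5$ to it. At $c=-\frac{22}5$ the vector $X$ is singular in the Virasoro vacuum module, so that module contributes another $\frac{84}5$. Hence $\mathrm{tr}(X)$ is a unit, while $(X,X)$ is not. It follows that $(\mathrm{tr},(X,\cdot))\colon T\to\cO_Z^2$ is an isomorphism. So $T$ is the set of all quasi-primary vectors on which both functionals are integral, and it is again determined.

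In both cases, choose $v$ such that $\partial^2L,X,v$ is a basis of $\Lambda[4]$. Then $D_N(v)=\rho_ND_4(v)^{e_N}$ is a unit. The form is integral on $\Lambda$, so the PBW monomials of $v$ are a basis of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(4)]
Let $p\in\ell=\ell_a$ have irrational $\psi$, and let $\cO_p$ be its local ring. By Proposition \ref{prop:interp}, each of $\cY^\psi(a)$ and $\cY^{\pi(\psi)}(\pi a)$ is a quotient of the fibre of some $\Lambda_d$ at a point of the orbit $S_3p$. Localize these two families at those points, and move them to $p$ by the action of $S_3$. We obtain two free graded $\cO_p$-lattices in $\cW_\F$.

Along $\ell$, both lattices equal $\cW_\ell$. Along every other curve through $p$, they agree by Lemmas \ref{lem:unimod} and \ref{lem:unique}. A free $\cO_p$-module is the intersection of its localizations at the primes of height one. So the two lattices coincide.

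Restrict this common lattice to $\ell$. Each of the two $Y$-algebras is obtained from the restriction by dividing by a direct summand, the one given by $\cB\otimes P_U$, and then specializing at $p$. By Theorem \ref{thm:main}(2), the two summands agree over $\C(\psi)$. Hence they are equal, and the specializations are isomorphic.
\end{proof}

\section{Classification of truncation curves}\label{sec:curves}

We return to the $(c,\lambda)$-plane. The function $c$ is constant on $\ell_a$ only when $\ell_a$ is one of the lines $\eta=0$ or $\eta=\pm h_i$. In these cases its value is degenerate.

We need one more fact from \cite{KL}. Suppose that $c$ is not degenerate. If $\det_4$ vanishes at $(c,\lambda)$, then $W^4$ is null, and the simple quotient is the simple Virasoro algebra. By the classification of coincidences in \cite[Thm.~8.1]{KL}, this happens exactly on the \emph{Virasoro curve}
$$49\lambda^2(c-25)(c-1)=1.$$
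This curve is $Z_{(1,2,4)}$; see also \cite[\S2.5]{CL2}.

\begin{thm}\label{thm:curves}
Let $Z$ be an irreducible curve in the $(c,\lambda)$-plane, other than the five lines on which $c$ is degenerate.
\begin{enumerate}
\item The determinant $\det_N$ vanishes on $Z$ if and only if $Z=Z_a$ for a label with $\frac12a_1a_2a_3\leq N$.
\item If $Z=Z_a$ is not the Virasoro curve, then the pullback of $\Wev(c,\lambda)$ to the generic point of $\ell_a$ is $\bar\cW_{\ell_a}$. Its nontrivial proper quotients are exactly the algebras $\cY^\psi(b)$ with $\ell_b=\ell_a$.
\end{enumerate}
\end{thm}

On the Virasoro curve, (2) holds with $W^4$ replaced by a normalized field, by Theorem \ref{thm:main}.

\begin{proof}
For $N\leq3$, the determinant $\det_N$ is a constant multiple of a power of $c$, and (1) is clear. For the Virasoro curve, (1) holds because $W^4$ and its derivatives are null. So assume that $N\geq4$ and that $\det_4$ does not vanish on $Z$.

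Suppose that $Z=Z_a$. Then $\beta(W^4)$ is a unit along $\ell_a$, and $\gamma(W^4)$ is regular. So $W^4$ is normalized, and both assertions follow from Theorem \ref{thm:main}.

Now suppose that $Z$ is none of the $Z_a$. It suffices to find a divisor of $\F$ which maps onto $Z$ and along which $\rho_N$ is a unit. For fixed $c\neq1,-\frac{22}5$, formula \eqref{eq:clambda} is a M\"obius transformation of $\tau$, whose determinant is a nonzero multiple of $c+24$. So near the generic point of $Z$ we may use $(c,\tau)\in\C\times\mathbb P^1$ as coordinates.

If $\tau\neq-1,\infty$, take $\eta=1$ and let the $h_i$ be the roots of
$$t^3+\tau t-\frac{1+\tau}{2c-1}.$$
This gives a preimage of $(c,\tau)$ with $\sigma_3\neq0$. Hence, unless $Z$ is one of the curves $\tau=-1$ and $\tau=\infty$, it is the image of a curve not contained in $\{\sigma_3=0\}$. That curve is not an integer line, so $\rho_N$ is a unit along it by Theorem \ref{thm:det}.

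For the two remaining curves, use the coordinates $(\psi^{-1},\delta)$ given by \eqref{eq:eta} with $d=0$ and $d=1$. The divisor $\psi^{-1}=0$ maps onto $\tau=\infty$ and $\tau=-1$, respectively. Along it, the equations of the lines of slope $d$ are units. These lines have total exponent $g_N(d)=r_N$ in $\Pi_N$. The equations of the other lines have simple poles, and $\sigma_3$ has a double pole. By \eqref{eq:g}, $\Pi_N$ has a pole of order
$$(4e_N+3r_N)-r_N-2r_N=4e_N.$$
Therefore $\rho_N$ is a unit along this divisor as well.
\end{proof}

The maximal ideal of $\Wev(c,\lambda)$ at a point is nonzero in weight $N$ exactly when that point lies on a component of $\det_N=0$. So Main Theorem \ref{mt3} follows from Theorem \ref{thm:curves}(1).

\end{document}
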